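# The Random Normal Matrix Model: Painlevé Asymptotics at Singular Boundary Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** The eigenvalues of a large random normal matrix fill a compact set called the droplet. For real analytic, strictly subharmonic potentials, the singular points of its boundary are double points and cusps. Universality of the local statistics is known in the bulk and at regular edges, while a Painlevé II limit at a double point has been found for one explicit family of potentials. We prove universality at all double points and cusps, of every order, in a double scaling limit. The limiting kernel is a transversal Gaussian times a one-dimensional kernel. The latter is the Hastings–McLeod Painlevé II kernel at a generic double point and the Painlevé $\mathrm I^2$ kernel at a generic cusp. We also prove convergence to the weakly non-Hermitian kernel where the width of the droplet is comparable to the interparticle distance. The proof glues a local model into the polynomial space by solving a $\bar\partial$-problem.

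*Keywords:* random normal matrices, $\bar\partial$-problem, double scaling limit, Painlevé transcendents.

## 1. Introduction and Main Results

This paper concerns the local behavior, as $n,N\to\infty$ with $n/N\to1$, of the distribution
$$
\frac1{Z_{n,N}}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^n e^{-NQ(z_j)}\,dA(z_j),\qquad z_j\in\mathbb C, \tag{1.1}
$$
where $dA$ is Lebesgue measure. It describes the eigenvalues of a random normal matrix and is closely tied to Laplacian growth [1, 2]. Let $\mathcal P_n$ be the space of polynomials of degree at most $n-1$, with norm $\|p\|_N^2=\int|p|^2e^{-NQ}dA$ and an orthonormal basis $\{p_j\}$. The process (1.1) is determinantal with kernel
$$
K_{n,N}(z,z')=\sum_{j=0}^{n-1}p_j(z)\overline{p_j(z')}\,e^{-N(Q(z)+Q(z'))/2}.
$$

For $\tau$ near $1$, let $V_\tau$ be the largest subharmonic function with $V_\tau\le Q$ and $V_\tau\le2\tau\log|z|+O(1)$ at infinity. Put $V=V_1$. The *droplet* is $S=\operatorname{supp}\Delta V$, where $\Delta=\partial_x^2+\partial_y^2$. We make the usual assumptions.

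- **(A1)** $Q:\mathbb C\to(-\infty,\infty]$ is continuous, not identically infinite, and $C^2$ where finite. Moreover, $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$.
- **(A2)** $Q$ is real analytic with $\Delta Q>0$ near $S$, and $Q>V$ outside $S$.

By [2, 3], $V_\tau$ is $C^1$, is harmonic off the contact set $\{V_\tau=Q\}$, and equals $2\tau\log|z|+O(1)$ at infinity. Also $\Delta V=\mathbf 1_S\Delta Q$.

In the interior of $S$, the rescaled kernel tends to the Ginibre kernel [4]. Hedenmalm and Wennman [5] proved universality of the error function kernel on a smooth outer boundary. Cronvall and Wennman [6] extended this to regular edges of droplets with several components.

The other boundary points are classified by Sakai's theorem [7]; see [8] for its application under (A2). If $\partial S$ is not a regular analytic arc at a point, a rigid motion takes that point to $0$ and gives, near $0$,
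$$
S=\{x+iy:\ x\in J,\ |y-\gamma(x)|\le\tfrac12x^\rho\alpha(x)\}. \tag{1.2}
$$
Here $\gamma,\alpha$ are real analytic near $0$, $\gamma(0)=\gamma'(0)=0$, and $a:=\alpha(0)>0$. There are two cases.

- *Double point:* $J=\mathbb R$ and $\rho\in\{2,4,\dots\}$. We set $m=1$.
- *Cusp:* $J=[0,\infty)$ and $2\rho\ge3$ is an odd integer. We set $m=2$. It is known that only $\rho\in\{\frac52,\frac92,\dots\}$ occurs, which also follows from Lemma 2.1.

Ameur, Kang, Makarov and Wennman [8] showed that the limit on the scale $N^{-1/2}$ at such a point is trivial. They obtained nontrivial subsequential limits at nearby moving points, and found their possible form under a translation invariance hypothesis.

For $Q=|z|^2-2c\log|z-z_*|$, Balogh, Bertola, Lee and McLaughlin [9] found Painlevé II asymptotics of the orthogonal polynomials. Krüger, Lee and Yang [10] then obtained the limiting kernels at and near the double point. Both works reduce planar orthogonality to a Riemann–Hilbert (RH) problem, using the special form of $Q$. To our knowledge, universality at double points has remained open, and no nontrivial limit at the tip of a cusp has been established.

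We settle both questions. With the odd integer $d=m(\rho+1)$, consider two transition zones.

- $\mathcal T_1$: $|z|=O(N^{-1/(\rho+1)})$ and $n-N=O(N^{1/d})$, the zone of the eigenvalues nearest to the singular point.
- $\mathcal T_2$: $|z|\asymp N^{-1/(2\rho)}$ and $n-N=O(1)$, where $S$ has width of order $N^{-1/2}$.

To state the result, put
$$
b=\tfrac12\Delta Q(0),\qquad \psi(\xi)=\xi+i\gamma(\xi),\qquad \ell=\Big(\frac8{mabN}\Big)^{1/(\rho+1)}. \tag{1.3}
$$
The map $\psi$ is conformal near $0$. Let $G$ be the Green function of the unbounded component of $\mathbb C\setminus S$, with $G=\log|z|+O(1)$ at infinity, extended by zero. Set
$$
\kappa=\lim_{y\downarrow0}\frac{G(iy)+G(-iy)}{2y}\quad(m=1),\qquad \kappa=\lim_{x\downarrow0}\frac{G(-x)}{\sqrt x}\quad(m=2).
$$
For $s\in\mathbb R$ and $\zeta=w^m$, define
$$
\theta_s(w)=\frac4dw^d+sw,\qquad h_s(\zeta)=\operatorname{sgn}(\operatorname{Im}w)\operatorname{Im}\theta_s(w),\qquad g(\zeta)=|\operatorname{Im}w|. \tag{1.4}
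$$
Thus $h_s=h_0+sg$. Let $\mathcal H_s$ be the space of entire functions $f\in L^2(\mathbb R)$ such that $|f|e^{-h_s}$ grows at most polynomially. With the $L^2(\mathbb R)$ norm, it is a Hilbert space with a reproducing kernel $\mathcal K_s$, positive on the diagonal (Appendix A). This kernel depends only on $\rho$ and $s$.

We write $\simeq$ for locally uniform convergence in the scaled variables, after multiplication by a factor $e^{i\vartheta_N(z)-i\vartheta_N(z')}$ with $\vartheta_N$ real. Such a factor does not change correlation functions.

**Theorem 1.1.** *Assume (A1) and (A2), and let $0$ be any singular boundary point, normalized as in (1.2). Then the following hold as $N\to\infty$.*

- *In the zone $\mathcal T_1$, suppose that $(n-N)\ell^{1/m}\to\sigma\in\mathbb R$, and put $s=\kappa\sigma$. For $z=\psi(\ell X+iY/\sqrt{bN})$ with $X,Y\in\mathbb R$, and $z'$ defined likewise,*
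$$
\frac{\ell}{\sqrt{bN}}K_{n,N}(z,z')\simeq\frac{e^{-(Y^2+Y'^2)/2}}{\sqrt\pi}\,\mathcal K_s(X,X'). \tag{1.5}
$$
*For $\rho=2$ and $\rho=\frac52$,*
$$
\mathcal K_s(X,X')=\frac{\phi_1(X')\phi_2(X)-\phi_1(X)\phi_2(X')}{2\pi i(X-X')}, \tag{1.6}
$$
*with $\phi_1,\phi_2$ given in Appendix B. For $\rho=2$, they are the $\Psi$-functions of the Hastings–McLeod solution of the Painlevé II equation,*
$$
q''=sq+2q^3,\qquad q(s)\sim\operatorname{Ai}(s),\quad s\to+\infty. \tag{1.7}
$$
*For $\rho=\frac52$, they are the $\Psi$-functions of the real pole-free solution of the Painlevé $\mathrm I^2$ equation.*

- *In the zone $\mathcal T_2$, suppose that $n-N=O(1)$, $x_N\in J$, and $\frac a2|x_N|^\rho\sqrt{bN}\to T\in(0,\infty)$. For $z=\psi(x_N+\zeta/\sqrt{bN})$ with $\zeta\in\mathbb C$, and $z'$ defined likewise,*
$$
\frac1{bN}K_{n,N}(z,z')\simeq\frac{e^{-((\operatorname{Im}\zeta)^2+(\operatorname{Im}\zeta')^2)/2}}{2\pi^{3/2}}\int_{-T}^Te^{ik(\zeta-\overline{\zeta'})-k^2}\,dk. \tag{1.8}
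$$

In particular, the eigenvalue spacing along the droplet is of order $N^{-1/3}$ at a generic double point and $N^{-2/7}$ at a generic cusp.

The limiting kernels have appeared in other ensembles. In Hermitian matrix models, the Painlevé II kernel describes the closing of a gap [11, 12], and the Painlevé $\mathrm I^2$ kernel describes a singular edge [13]. The kernel (1.8) was found by Fyodorov, Khoruzhenko and Sommers [14].

Our method adapts the treatment of transition zones of the Degasperis–Procesi equation by Wang, Zhou and Fan [15], which builds on the $\bar\partial$-steepest descent method of [16]. A double scaling reduces the phase to $\theta_s$, a Painlevé model is inserted locally, and the cost of a non-analytic extension is controlled by a pure $\bar\partial$-problem.

For general $Q$ no contour RH problem is available. We therefore replace the small-norm step by the extremal property of reproducing kernels and Hörmander's estimate. Identifying a limit through a space of entire functions follows Lubinsky [17] and, in the plane, Cronvall and Wennman [6]. The description of such spaces as Toeplitz kernels is taken from [18].

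Section 2 describes $V_\tau$ near the singular point. Sections 3 and 4 prove Theorem 1.1 in $\mathcal T_1$ and $\mathcal T_2$, respectively. Appendix A treats the spaces $\mathcal H_s$, and Appendix B relates them to the Painlevé RH problems.

## 2. The Obstacle Function near a Singular Point

Throughout, $c,C$ are positive constants independent of $N$, and $t=2(\tau-1)$. Near $0$, we regard sets and functions of $z$ as sets and functions of $\xi=u+iv$ through $z=\psi(\xi)$. By Sakai's classification, every point of $S$ lies in the closure of a component of $\operatorname{int}S$. In particular, $G$ is continuous on $\mathbb C$.

### 2.1. Local expansions

Let $\Lambda$ be holomorphic near $0$, with $\operatorname{Re}\Lambda$ having the same Cauchy data as $Q$ on $v=0$. Then
$$
Q=\operatorname{Re}\Lambda+B(\xi)v^2,\qquad B(0)=b, \tag{2.1}
$$
with $B$ real analytic. Put $U=V-\operatorname{Re}\Lambda$. By (1.2), near $0$,
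$$
\{u\in J,\ |v|\le\tfrac a4|u|^\rho\}\subset S\subset\{u\in J,\ |v|\le a|u|^\rho\}. \tag{2.2}
$$

**Lemma 2.1.** *At a cusp, $d\equiv3\pmod 4$. In both cases, near $0$,*
$$
U(\xi)=\tfrac14mab\,h_0(\xi)+O(|\xi|^{\rho+3/2}), \tag{2.3}
$$
$$
|G-G_0|\le C_0|\xi|^{2/m},\qquad G_0(\xi):=\kappa g(\xi)+\kappa'v\ge0, \tag{2.4}
$$
$$
Q-V\ge c\,G^d. \tag{2.5}
$$
*Here $\kappa'$ is a real constant, equal to zero at a cusp.*

*Proof.* On $S$, (2.2) gives $U,h_0=O(|\xi|^{2\rho})$ and $g=O(|\xi|^{2/m})$, while $G=0$. So the three estimates hold there.

Off $S$, we use the holomorphic map
$$
\Phi(w)=\psi^{-1}\big(\psi(w^m)+\tfrac i2w^{m\rho}\alpha(w^m)\big)=w^m+\tfrac{ia}2w^{m\rho}(1+O(w)).
$$
For $m=1$, it maps a small upper half-disc conformally onto the local region above $S$. The region below $S$ is treated by a rotation through $\pi$, which preserves $h_0$ and $g$. For $m=2$, $\Phi$ is the square of a conformal map $w+O(w^2)$, and it maps the half-disc conformally onto the whole local complement of $S$. In both cases the diameter is mapped into $\partial S$.

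The function $2i\partial U=U_v+iU_u$ is continuous, and holomorphic off $S$. Since $Q-V\ge0$ vanishes on $S$, we have $\nabla U=\nabla(Bv^2)$ there. Hence $(U_v+iU_u)\circ\Phi$ is real analytic on the diameter, and
$$
(U_v+iU_u)(\Phi(w))=ab\,w^{m\rho}(1+O(w)). \tag{2.6}
$$
By boundary uniqueness, the holomorphic extension of these boundary values agrees with $(U_v+iU_u)\circ\Phi$ in the half-disc. Thus (2.6) holds there too. Integration shows that $U\circ\Phi$ extends harmonically to a full disc, with
$$
U(\Phi(w))=\frac{mab}{d}\operatorname{Im}w^d+O(|w|^{d+1}).
$$
This proves (2.3). At a cusp, $U=V-Q\le0$ on the negative axis. This forces $\operatorname{Im}i^d=-1$, so $d\equiv3\pmod4$ and $d\ge7$.

The function $G\circ\Phi$ is nonnegative and harmonic in the half-disc, and vanishes on the diameter. By reflection it equals $(c_1+O(|w|))\operatorname{Im}w$ with $c_1\ge0$. Applying this on each side of $S$ gives (2.4), and also $G\circ\Phi\le C\operatorname{Im}w$.

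It remains to prove that $D:=(Q-V)\circ\Phi\ge c(\operatorname{Im}w)^d$. The function $D$ extends real analytically and vanishes to second order on the diameter. So $D=(\operatorname{Im}w)^2D_1$ with $D_1$ real analytic. If $m=1$, then $D_1(0)=b$, which suffices.

If $m=2$, then $D_1=4b(\operatorname{Re}w)^2+O(|w|^3)$, which suffices for $\operatorname{Im}w\le|\operatorname{Re}w|$. In the remaining sector, $\arg\xi$ stays away from $0$, and
$$
Q-V=Bv^2-\tfrac12ab\,h_0(\xi)+O(|\xi|^{\rho+3/2})\ge c|\xi|^{\rho+1}\ge c'|w|^d.
$$
Indeed, $-h_0\ge c|\xi|^{\rho+1}$ in a fixed sector about the negative axis, and $v^2\ge c|\xi|^2$ in the other directions under consideration. ∎

### 2.2. Dependence on the mass

The next lemma is a planar form of the familiar differentiation formula for equilibrium potentials with respect to the mass; compare [19].

**Lemma 2.2.** *We have $V_\tau\le V+tG$ on $\mathbb C$. Given $\eta>0$ and a compact set, $V_\tau\ge V+tG-\eta|t|$ on that set for all small $|t|$.*

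*Proof.* The function $V_\tau-V-tG$ is subharmonic off $S$, bounded at infinity, and nonpositive on $S$. The maximum principle gives the upper bound.

By (A1) and (A2), $Q-V\ge c_\eta G$ on $\{G\ge\eta\}$. For small $t>0$, the function $V+t\max(G-\eta,0)$ is therefore a competitor in the definition of $V_\tau$.

For $t<0$, exhaust $\operatorname{int}S$ by increasing finite unions of closed discs, with Green functions $G_j\ge G$. These decrease to a subharmonic function vanishing on $\operatorname{int}S$. A nondegenerate connected set is non-thin at every point of its closure [20, Theorem 3.8.3], so the limit vanishes on $S$. By the maximum principle it equals $G$, and by Dini's theorem the convergence is locally uniform.

Mollifying a suitable $G_j$ gives a smooth $W\ge0$ with $W\le G+\eta$ on the given compact set, $W=\log|z|+O(1)$ at infinity, and $\operatorname{supp}\Delta W\subset\operatorname{int}S$. For small $t<0$, $V+tW$ is subharmonic and hence a competitor. ∎

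The error $\eta|t|$ is too large for the double scaling limit. We improve it near $0$.

**Lemma 2.3.** *Let $t=O(N^{-1+1/d})$ and $\eta>0$. In a neighborhood of $0$ independent of $N$, and for large $N$,*
$$
V_\tau-V\ge tG_0-\eta|t|g(\xi)-C_0|t||\xi|^{2/m}-C\frac{\log N}N. \tag{2.7}
$$

*Proof.* Take a nonnegative even function in $C_c^\infty(\mathbb R)$ that vanishes on $[-\frac34,\frac34]$ and equals $2$ at $\pm1$. Its Poisson extension $P(w)$ to both half-planes is even and Lipschitz. For $\xi=w^m$, put $\omega(\xi)=P(w)+C_1|\operatorname{Im}w|$. For large $C_1$, the function $\omega$ is nonnegative and harmonic off $J$, and
$$
0\le\Delta\omega\le2C_1\Delta g,\qquad \omega\ge1\ \text{ on }|\xi|=1,\qquad \omega\le2C_1g\ \text{ on }|\xi|\le\tfrac12.
$$
Set $\omega_r(\xi)=r^{2/m}\omega(\xi/r)$, so that $\omega_r\le2C_1r^{1/m}g$ on $|\xi|\le r/2$. Fix a small $r$ such that $2(C_0+1)C_1r^{1/m}\le\eta$, and such that the results of Section 2.1 and $\Delta_\xi Q\ge b$ hold on $|\xi|\le r$. By Lemma 2.2, for large $N$,
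$$
V_\tau-V\ge tG-|t|r^{2/m}\quad\text{on }|\xi|=r. \tag{2.8}
$$

*Case $t\ge0$.* By (2.5) and Young's inequality,
$$
tG\le Q-V+Ct^{d/(d-1)}\le Q-V+C_2/N.
$$
Hence $V_\tau-V-tG+t\omega_r+C_2/N$ is nonnegative on $\{V_\tau=Q\}$, a set containing $S$. It is nonnegative on the circle by (2.8), and harmonic in the rest of the disc. So it is nonnegative throughout, and (2.4) gives (2.7).

*Case $t<0$.* The function $W=G_0+(C_0+1)\omega_r$ is nonnegative and subharmonic, with $\Delta W\le C\Delta g$. The measure $\Delta g$ is carried by $J$, with density a constant times $|u|^{1/m-1}$.

Let $W_N$ be a radial mollification of $W$ at radius $\varrho=L\ell^\rho$. Since $|t|\le CN^{-1}\ell^{-1/m}$ and $N\ell^{\rho+1}$ is constant, we have in the disc
$$
0\le|t|(W_N-W)\le C|t|\varrho^{1/m}=o(N^{-1}),
$$
$$
|t|\Delta W_N\le C|t|\ell^{1/m-1}\varrho^{-1}\le C'/L\qquad\text{for }|\xi|\ge\ell.
$$
Fix $L$ with $C'/L\le b$. By (2.2), there is a fixed $R\ge1$ such that the part of $\operatorname{supp}\Delta W_N$ in $R\ell\le|\xi|\le r$ lies in $S$. On this annulus, therefore, $|t|\Delta W_N\le\Delta V$.

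Let $\nu$ be the restriction of $|t|\Delta W_N$ to $|\xi|<R\ell$. Its mass is $O(|t|\ell^{1/m})=O(1/N)$, and its density is at most $N^C$. Its Green potential $\Pi$ in the disc, normalized by $\Delta\Pi=-\nu$, thus satisfies $0\le\Pi\le CN^{-1}\log N$.

Now $V_\tau-V+|t|W_N+\Pi$ is nonnegative on $\{V_\tau=Q\}$, nonnegative on the circle by (2.4) and (2.8), and superharmonic elsewhere in the disc. The minimum principle gives (2.7). ∎

## 3. Painlevé Asymptotics in Transition Zone $\mathcal T_1$

From now on, $\tau=(n-1)/N$ and $\delta=n-1-N=Nt/2$. Thus $\delta\ell^{1/m}\to\sigma$.

### 3.1. Double scaling

Put
$$
\xi=\ell\zeta,\qquad \zeta=X+i\varepsilon_NY,\qquad \varepsilon_N=\frac1{\ell\sqrt{bN}},\qquad R_N=\ell^{-1/(2\rho+4)}.
$$
Since $\rho\ge2$, we have $\varepsilon_N=O(\ell^{1/2})$. Define
$$
A_N(\xi)=\tfrac N2\Lambda(\xi)-i\delta\kappa'\xi,\qquad c_N^2=\frac{\sqrt\pi\,\ell}{\sqrt{bN}},\qquad (\mathcal L_Np)(\zeta)=c_N\,p(\psi(\xi))\,e^{-A_N(\xi)}.
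$$
On $|\zeta|\le R_N$,
$$
|p|^2e^{-NQ}dA=|\mathcal L_Np|^2\,\varpi_N\,dX\,dY,\qquad \varpi_N=\pi^{-1/2}|\psi'|^2e^{2\operatorname{Re}A_N-NQ}. \tag{3.1}
$$
By (2.1), uniformly in this disc,
$$
2\operatorname{Re}A_N-NQ=-(1+o(1))Y^2+o(1)Y. \tag{3.2}
$$
Hence $\varpi_N\to\pi^{-1/2}e^{-Y^2}$ locally uniformly, $\varpi_N\le Ce^{-Y^2/2}$, and $\varpi_N\ge c$ for $|Y|\le1$.

For fixed $s'$, the function $h_{s'}$ is bounded above on $\mathbb R$. So $h_{s'}(\zeta)\le C+CR_N^\rho|\operatorname{Im}\zeta|$ in the disc. Since $R_N^\rho\varepsilon_N\to0$, this gives
$$
h_{s'}(X+i\varepsilon_NY)\le C(1+|Y|),\qquad|\zeta|\le R_N. \tag{3.3}
$$

**Proposition 3.1.** *For every $\eta>0$, all large $N$, and $|\zeta|\le R_N$,*
$$
2h_{s-\eta}(\zeta)-C\log N\le NV_\tau-2\operatorname{Re}A_N\le N(V+tG)-2\operatorname{Re}A_N\le2h_{s+\eta}(\zeta)+C. \tag{3.4}
$$

*Proof.* By the choice of $R_N$, both $N|\xi|^{\rho+3/2}$ and $N|t||\xi|^{2/m}$ tend to zero uniformly. By (1.3) and (2.3), $NU=2h_0(\zeta)+o(1)$. Also
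$$
NtG_0=2\kappa\delta\ell^{1/m}g(\zeta)+2\delta\kappa'v,\qquad N|t|g(\xi)\le Cg(\zeta).
$$
Since $\kappa\delta\ell^{1/m}\to s$, the upper bounds follow from Lemma 2.2 and (2.4). The lower bound follows from Lemma 2.3. ∎

### 3.2. Matching with the local model

The first step removes the powers of $N$ from the a priori bound on a polynomial.

**Proposition 3.2.** *The functions $f_N=\mathcal L_Np$, with $p\in\mathcal P_n$ and $\|p\|_N\le1$, are uniformly bounded on each compact set for large $N$. Every locally uniform limit $f$ along a sequence $N\to\infty$ belongs to $\mathcal H_s$ and satisfies $\|f\|\le1$.*

*Proof.* The mean value inequality on discs of radius $1/N$ gives $|p|^2e^{-NQ}\le CN^2$ on $S$. The function $\log|p|^2-N(V+tG)$ is subharmonic off $S$ and bounded above at infinity. So $|p|^2\le CN^2e^{N(V+tG)}$ everywhere. For fixed $s'>s$, (3.4) yields
$$
|f_N(\zeta)|\le N^Ce^{h_{s'}(\zeta)},\qquad|\zeta|\le R_N. \tag{3.5}
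$$
Next apply the mean value inequality on discs of radius $\varepsilon_N$ with real centers, and integrate over the centers. By (3.1),
$$
\int_{-R_N/2}^{R_N/2}|f_N(X)|^2dX\le\frac2\pi\iint_{|Y|\le1,\ |\zeta|\le R_N}|f_N(\zeta)|^2\,dX\,dY\le C. \tag{3.6}
$$

Let $\beta=(m-1)/2$, $r_N=(R_N/2)^{1/m}$ and $F_N(w)=f_N(w^m)$. On the upper half-disc of radius $r_N$, consider
$$
Z_N(w)=w^\beta e^{i\theta_{s'}(w)}F_N(w)\big(1-iw/\sqrt{r_N}\big)^{-M}.
$$
By (3.6), its $L^2$ norm on the diameter is bounded. By (3.5), its modulus on the semicircle is at most $N^Cr_N^{\beta-M/2}$. Since $r_N\ge N^c$, we can fix $M$ so that this is at most $1/N$.

By Cauchy's formula, for $|w|\le r_N/2$ the function $Z_N$ differs by $O(1/N)$ from its Cauchy integral over the diameter. That integral is bounded in $H^2(\mathbb C_+)$. The same argument applies in the lower half-plane. Therefore, on bounded sets,
$$
|F_N(w)|\le C|w|^{-\beta}|\operatorname{Im}w|^{-1/2}.
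$$
The right side is locally integrable in the plane, so the mean value inequality gives local boundedness.

For a limit $F(w)=f(w^m)$, we obtain $w^\beta e^{\pm i\theta_{s'}}F\in H^2(\mathbb C_\pm)$ for every $s'>s$. These Hardy spaces are closed in $L^2(\mathbb R)$, so we may let $s'\downarrow s$. Lemma A.1 then gives $f\in\mathcal H_s$. Fatou's lemma in (3.1) gives $\|f\|\le1$. ∎

### 3.3. Asymptotic analysis on a pure $\bar\partial$-problem

Let $\mathcal D_s$ consist of the entire functions $f$ such that, for some $s'<s$ and every $M$,
$$
|f(\zeta)|\le C_M(1+|\zeta|)^{-M}e^{h_{s'}(\zeta)}. \tag{3.7}
$$
By Lemma A.2, $\mathcal D_s$ is dense in $\mathcal H_s$.

**Proposition 3.3.** *For each $f\in\mathcal D_s$ there are $P_N\in\mathcal P_n$ such that $\mathcal L_NP_N\to f$ locally uniformly and $\|P_N\|_N\to\|f\|$.*

*Proof.* Let $0\le\chi\le1$ be smooth, supported in $|\zeta|<1$, and equal to $1$ on $|\zeta|\le\frac12$. Define the non-analytic extension
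$$
\widetilde P_N(z)=c_N^{-1}\chi(\zeta/R_N)f(\zeta)e^{A_N(\xi)},
$$
taken to be zero outside the image of $|\zeta|\le R_N$. By (3.3) and (3.7), its integrand in (3.1) is at most $C(1+|X|)^{-2}e^{C|Y|-Y^2/2}$. Dominated convergence gives $\|\widetilde P_N\|_N\to\|f\|$.

The function $\bar\partial\widetilde P_N$ is supported in $R_N/2\le|\zeta|\le R_N$. Use the lower bound in (3.4) with $\eta=s-s'$. It gives
$$
|\bar\partial\widetilde P_N|^2e^{-NV_\tau}\le C_MN^CR_N^{-2M},
$$
where the exponent $C$ does not depend on $M$.

Since $NV_\tau$ is subharmonic, Hörmander's theorem [21, Theorem 4.4.2] provides a solution of $\bar\partial E_N=\bar\partial\widetilde P_N$ with
$$
\int\frac{|E_N|^2e^{-NV_\tau}}{(1+|z|^2)^2}\,dA\le\int|\bar\partial\widetilde P_N|^2e^{-NV_\tau}dA. \tag{3.8}
$$
The right side decays faster than every power of $N$.

Put $P_N=\widetilde P_N-E_N$. This function is entire, and $\int|P_N|^2(1+|z|)^{-2n-2}dA<\infty$, because $NV_\tau=2(n-1)\log|z|+O(1)$ for fixed $N$. Hence $P_N\in\mathcal P_n$.

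We have $Q\ge V_\tau$ everywhere. By (A1) and Lemma 2.2, also $Q-V_\tau\ge c\log|z|$ outside a fixed disc. Thus $e^{-NQ}\le Ce^{-NV_\tau}(1+|z|^2)^{-2}$ for large $N$, and (3.8) gives $\|E_N\|_N\to0$.

Finally, $\mathcal L_NE_N$ is holomorphic for $|\zeta|<R_N/2$. By (3.8) and the upper bound in (3.4), it tends to zero in $L^2$ on each compact set, hence locally uniformly. ∎

### 3.4. Proof of Theorem 1.1 for $\mathcal T_1$

Let $L_N(\zeta,\zeta')=\sum_j\mathcal L_Np_j(\zeta)\,\overline{\mathcal L_Np_j(\zeta')}$. Then
$$
L_N(\zeta,\zeta)=\max_{\|p\|_N\le1}|\mathcal L_Np(\zeta)|^2,\qquad \mathcal K_s(\zeta,\zeta)=\max_{\|f\|\le1}|f(\zeta)|^2.
$$
Proposition 3.2 shows that $L_N$ is locally bounded and that $\limsup L_N(\zeta,\zeta)\le\mathcal K_s(\zeta,\zeta)$. Proposition 3.3 and the density of $\mathcal D_s$ give $\liminf L_N(\zeta,\zeta)\ge\mathcal K_s(\zeta,\zeta)$. Both hold for every $\zeta\in\mathbb C$.

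A function holomorphic in $(\zeta,\overline{\zeta'})$ is determined by its values on the diagonal. By Montel's theorem, $L_N\to\mathcal K_s$ locally uniformly on $\mathbb C^2$. Now
$$
c_N^2K_{n,N}(z,z')=L_N(\zeta,\zeta')\,e^{A_N(\xi)-NQ(z)/2}\,\overline{e^{A_N(\xi')-NQ(z')/2}}.
$$
Take $\vartheta_N=-\operatorname{Im}A_N$. Then (3.2) and $\varepsilon_N\to0$ give (1.5). Formula (1.6) is proved in Appendix B. ∎

## 4. Asymptotics in Transition Zone $\mathcal T_2$

### 4.1. Scaling and the local model

In this section, replace the quantities of Section 3.1 by
$$
\ell=(bN)^{-1/2},\qquad \xi=x_N+\ell\zeta,\qquad \varepsilon_N=1,\qquad R_N=N^{1/8},\qquad A_N=\tfrac N2\Lambda.
$$
Define $c_N$ and $\mathcal L_N$ by the same formulas as before. The model phase is now $\theta_s(\zeta)=s\zeta$, with $h_s(\zeta)=s|\operatorname{Im}\zeta|$ and $s=T$. Relations (3.1)–(3.3) follow at once from (2.1).

To check (3.4), note that $|x_N|\ge cN^{-1/4}$, so $\xi/x_N\to1$ uniformly for $|\zeta|\le R_N$. On the part of $S$ in this disc, (2.1) and (2.2) give $Y=O(1)$ and $\partial_Y(NU)=O(1)$. Off $S$, (2.6) gives
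$$
\partial_Y(NU)=\operatorname{sgn}(Y)\,N\ell ab|x_N|^\rho(1+o(1))=\operatorname{sgn}(Y)\,(2T+o(1)).
$$
Since $U=0$ for $Y=0$, integration yields
$$
NU=(2T+o(1))|Y|+O(1).
$$
Here $t=O(1/N)$, so $NtG$ and $N(V_\tau-V)$ are locally bounded, by Lemma 2.2. This proves (3.4).

The model space is the Paley–Wiener space of functions $f(\zeta)=\int_{-T}^T\hat f(k)e^{ik\zeta}dk$, with norm
$$
\|f\|^2=\frac1{\sqrt\pi}\iint|f(X+iY)|^2e^{-Y^2}dX\,dY=2\pi\int_{-T}^T|\hat f(k)|^2e^{k^2}dk. \tag{4.1}
$$
Its reproducing kernel is $\frac1{2\pi}\int_{-T}^Te^{ik(\zeta-\overline{\zeta'})-k^2}dk$.

### 4.2. Proof of Theorem 1.1 for $\mathcal T_2$

The estimates in Propositions 3.2 and 3.3 depend on the scaling only through (3.1)–(3.4), the inequality $R_N\ge N^c$, and polynomial bounds on $\ell^{\pm1}$ and $c_N^{\pm1}$. All of these hold here.

The proof of Proposition 3.2, with $w=\zeta$ and $\beta=0$, gives local boundedness. It also shows that every limit satisfies $e^{\pm iT\zeta}f\in H^2(\mathbb C_\pm)$. By the Paley–Wiener theorem, $f$ lies in the model space. By Fatou's lemma, its norm (4.1) is at most one.

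The functions with $\hat f\in C_c^\infty(-T,T)$ are dense and satisfy (3.7). The proof of Proposition 3.3 applies to them, with limiting norm (4.1). The argument of Section 3.4 now gives (1.8). ∎

## Appendix A. The Model Spaces

We return to the notation (1.4), with $\beta=(m-1)/2$. Let $\mathcal E_s$ be the space of entire $F$ such that
$$
(w\pm i)^\beta e^{\pm i\theta_s}F\in H^2(\mathbb C_\pm),\qquad\text{with norm}\quad \|F\|_*^2=\int_{\mathbb R}|F|^2(1+w^2)^\beta dw.
$$
Since $F$ is entire, replacing $(w\pm i)^\beta$ by $w^\beta$ gives the same set. The spaces $\mathcal E_s$ increase with $s$ and are invariant under $F(w)\mapsto F(-w)$.

Let $\mathsf P_\pm$ be the projections of $L^2(\mathbb R)$ onto $H^2(\mathbb C_\pm)$. With principal branches, define a unimodular function on $\mathbb R$ and two operators on $H^2(\mathbb C_+)$ by
$$
\mu_s=e^{2i\theta_s}\frac{(w+i)^\beta}{(w-i)^\beta},\qquad \mathsf T_s=\mathsf P_+\mu_s,\qquad \Gamma_s=\mathsf P_-\mu_s.
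$$
The map $F\mapsto Z=(w+i)^\beta e^{i\theta_s}F$ is an isometry of $\mathcal E_s$ onto $\ker\mathsf T_s^*$. For surjectivity, let $Z\in H^2(\mathbb C_+)$ with $\bar\mu_sZ\in H^2(\mathbb C_-)$. The two resulting expressions for $F$ have the same $L^2_{\rm loc}$ boundary values, and they glue by Morera's theorem. In particular, $\mathcal E_s$ is complete.

**Lemma A.1.** *An entire function $f$ belongs to $\mathcal H_s$ if and only if $F(w)=f(w^m)$ belongs to $\mathcal E_s$. The norms $\|f\|$ and $\|F\|_*$ are equivalent, and $\mathcal H_s$ is a reproducing kernel Hilbert space.*

*Proof.* A function holomorphic on a closed half-plane, with polynomial growth and $L^2$ boundary values, belongs to $H^2$. So $f\in\mathcal H_s$ implies $F\in\mathcal E_s$.

Conversely, $F\in\mathcal E_s$ satisfies $|F(w)|\le C\|F\|_*|\operatorname{Im}w|^{-1/2}e^{h_s(w^m)}$. Average over a disc of radius $(1+|w|)^{1-d}$, on which $h_s(w^m)$ varies by $O(1)$. This gives
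$$
|F(w)|\le C\|F\|_*(1+|w|)^{(d-1)/2}e^{h_s(w^m)}. \tag{A.1}
$$
For $m=1$, the two norms coincide.

For $m=2$, we have $\int_0^\infty|f|^2dx=\int_{\mathbb R}|w||F|^2dw$ and $h_s(-x)=-\frac4dx^{d/2}+s\sqrt x$ for $x>0$. So (A.1) gives $\|f\|\le C\|F\|_*$. In the other direction, $w^{1/2}e^{\pm i\theta_s}F$ has $H^2$ norm at most $\|f\|$. Hence $|F|\le C\|f\|\,|w\operatorname{Im}w|^{-1/2}$ on $|w|\le2$. The mean value inequality gives $\sup_{[-1,1]}|F|\le C\|f\|$, and so $\|F\|_*\le C\|f\|$.

Completeness follows from that of $\mathcal E_s$, and point evaluations are bounded by (A.1). ∎

**Lemma A.2.** *The set $\mathcal D_s$ is dense in $\mathcal H_s$, and $\mathcal K_s(\zeta,\zeta)>0$ for every $\zeta$.*

*Proof.* Since $d\ge3$ is odd, $\mu_s$ is bounded and holomorphic in $0\le\operatorname{Im}w\le\frac12$. On the upper edge, $|\mu_s|\le Ce^{-c(\operatorname{Re}w)^2}$. For $Z(w)=\int_0^\infty\hat Z(y)e^{iwy}dy$, the Fourier transform of $\mu_sZ$ can therefore be computed on that edge:
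$$
k(x)=\frac1{2\pi}\int_{\mathbb R+i/2}\mu_sZe^{iwx}dw=\int_0^\infty\mathfrak a_s(x+y)\hat Z(y)\,dy,
$$
where
$$
\mathfrak a_s(x)=\frac1{2\pi}\int_{\mathbb R+i/2}\mu_se^{iwx}dw=O(e^{-x/2}).
$$
The function $k$ is entire, and its restriction to $x>0$ represents $\Gamma_sZ$. Thus $\Gamma_s$ is Hilbert–Schmidt.

If $\|\Gamma_s\|=1$, the norm is attained at some $Z\ne0$. Then $k=0$ for $x<0$, so $k\equiv0$, a contradiction. Hence $\|\Gamma_s\|<1$. Moreover, $\mu_s=\mu_{s_0}e^{2i(s-s_0)w}$ gives $\|\Gamma_s\|\le\|\Gamma_{s_0}\|$ for $s\ge s_0$.

It follows that $\mathsf T_s^*\mathsf T_s=I-\Gamma_s^*\Gamma_s$ is invertible, locally uniformly in $s$. Since $\mathsf T_s$ and $\mathsf T_s^*$ are strongly continuous in $s$, so is the orthogonal projection
$$
I-\mathsf T_s(\mathsf T_s^*\mathsf T_s)^{-1}\mathsf T_s^*
$$
onto $\ker\mathsf T_s^*$. Consequently $\bigcup_{s'<s}\mathcal E_{s'}$ is dense in $\mathcal E_s$. Taking even parts when $m=2$, we see that $\bigcup_{s'<s}\mathcal H_{s'}$ is dense in $\mathcal H_s$.

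Let $\lambda$ be the Fourier transform of a smooth even probability density supported in $[-1,1]$. Then $|\lambda(w)|\le C_M(1+|w|)^{-M}e^{|\operatorname{Im}w|}$. For $f\in\mathcal H_{s'}$ and $0<\eta<s-s'$, the entire function $f(\zeta)\lambda(\eta\zeta^{1/m})$ lies in $\mathcal D_s$. It tends to $f$ as $\eta\to0$, by dominated convergence in $\|\cdot\|_*$. This proves density.

Finally, the range $\mathsf T_{s-1}(e^{2iw}H^2)$ of $\mathsf T_s$ is closed. It is a proper subspace, because $\mathsf T_{s-1}$ is injective. So there is a nonzero $F\in\mathcal E_s$. Either its even part, or its odd part divided by $w$, is a nonzero even element. Hence $\mathcal H_s\ne\{0\}$ in both cases. Dividing out a zero preserves $\mathcal H_s$, so its elements have no common zero. ∎

## Appendix B. The Painlevé RH Models

Let $\sigma_3=\operatorname{diag}(1,-1)$.

**RH problem B.1.** Find a $2\times2$ matrix function $\Psi$ with the following properties.

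- $\Psi$ is analytic in $\mathbb C\setminus\mathbb R$, continuous up to $\mathbb R$ from each side, and $\det\Psi=1$.
- $\Psi_+=\Psi_-\begin{pmatrix}1&1\\0&1\end{pmatrix}$ on $\mathbb R$.
- $\Psi(\zeta)e^{-h_s(\zeta)\sigma_3}=O((1+|\zeta|)^{1/4})$.

**Proposition B.2.** *If $\Psi$ solves RH problem B.1 and has first column $\phi=(\phi_1,\phi_2)^T$, then (1.6) holds.*

*Proof.* The column $\phi$ is entire, and the second column $\tilde\phi$ satisfies $\tilde\phi_+-\tilde\phi_-=\phi$. For $\zeta_0\in\mathbb C_+$, put
$$
k_{\zeta_0}(\zeta)=\frac{\det(\phi(\zeta_0),\phi(\zeta))}{2\pi i(\zeta-\zeta_0)}.
$$
This function is entire and $O((1+|\zeta|)^{-3/4}e^{h_s})$, so it lies in $\mathcal H_s$.

For $f\in\mathcal D_s$, the product $f\tilde\phi$ decays faster than every power. Write $\phi=\tilde\phi_+-\tilde\phi_-$ and close the contours in the two half-planes. This gives
$$
\int_{\mathbb R}fk_{\zeta_0}\,dX=f(\zeta_0)\det\Psi(\zeta_0)=f(\zeta_0).
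$$
By density, the identity holds for all $f\in\mathcal H_s$. Since $\mathcal H_s$ is invariant under $f\mapsto\overline{f(\bar\zeta)}$, it follows that $k_{\zeta_0}=\mathcal K_s(\cdot,\bar\zeta_0)$. Letting $\zeta_0\to X'$ gives (1.6). ∎

**The case $\rho=2$.** Here $\theta_s=\frac43\zeta^3+s\zeta$. Orient the rays $\arg\zeta=\pm\frac\pi6,\pm\frac{5\pi}6$ from left to right. For every real $s$, there is a locally bounded matrix $\Psi^{\rm II}$, analytic off these rays and of determinant one, with the following properties [12, 22].

- Its jump is $\begin{pmatrix}1&0\\1&1\end{pmatrix}$ on the upper rays and $\begin{pmatrix}1&-1\\0&1\end{pmatrix}$ on the lower rays.
- $\Psi^{\rm II}e^{i\theta_s\sigma_3}=I+O(\zeta^{-1})$ at infinity.

The function $q(s)=2i\lim_{\zeta\to\infty}\zeta(\Psi^{\rm II}e^{i\theta_s\sigma_3})_{12}$ is the solution (1.7). Up to conjugation, this is the model problem of [15] with a Stokes multiplier of modulus one.

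The restrictions of $\Psi^{\rm II}$ to the left and right sectors continue to the same entire matrix, with columns $M_1,M_2$. Set
$$
\Psi=(M_1+M_2,\ M_2)\ \text{ in }\mathbb C_+,\qquad \Psi=(M_1+M_2,\ -M_1)\ \text{ in }\mathbb C_-.
$$
The determinant and jump conditions are immediate. In the top and bottom sectors, these columns are those of $\Psi^{\rm II}$, up to order and sign. In the side sectors, $h_s\ge-C$. The growth condition follows in both cases, so (1.6) holds with $\phi=M_1+M_2$.

**The case $\rho=\frac52$.** Orient $\mathbb R$ and the rays $\arg\zeta=\pm\frac{6\pi}7$ from left to right, and put $\Theta=\frac1{105}\zeta^{7/2}+x\zeta^{1/2}$. Claeys and Vanlessen [23] proved that, for every real $x$, there is a locally bounded matrix $\Psi^{\rm I}$, analytic off this contour and of determinant one, with the following properties.

- Its jumps are $\begin{pmatrix}1&1\\0&1\end{pmatrix}$ on $\mathbb R_+$, $\begin{pmatrix}0&1\\-1&0\end{pmatrix}$ on $\mathbb R_-$, and $\begin{pmatrix}1&0\\1&1\end{pmatrix}$ on the two rays.
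- $\Psi^{\rm I}e^{\Theta\sigma_3}=O(|\zeta|^{1/4})$ at infinity.

It is the $\Psi$-function of the real pole-free solution of the Painlevé $\mathrm I^2$ equation at time zero,
$$
x+\tfrac16y^3+\tfrac1{24}(y_x^2+2yy_{xx})+\tfrac1{240}y_{xxxx}=0.
$$
Multiply $\Psi^{\rm I}$ on the right by $\begin{pmatrix}1&0\\\pm1&1\end{pmatrix}$ in the sectors $\frac{6\pi}7<\pm\arg\zeta<\pi$. The resulting matrix $\widehat\Psi$ has the single jump $\begin{pmatrix}1&1\\0&1\end{pmatrix}$ on $\mathbb R$. It obeys the same growth bound, because $\operatorname{Re}\Theta\le C$ in these sectors.

With $x=-60^{-1/7}s$, we have $-\operatorname{Re}\Theta(-60^{2/7}\zeta)=h_s(\zeta)$. Therefore
$$
\Psi(\zeta)=\sigma_3\widehat\Psi(-60^{2/7}\zeta)\sigma_3
$$
solves RH problem B.1, and its first column gives (1.6).
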